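\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\Lop}{\mathcal L}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Nn}{\mathcal N}
\newcommand{\En}{\mathcal E}
\newcommand{\pa}{\partial}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dom}{\operatorname{dom}}

\begin{document}

\title{On absence of eigenvalues and Landau damping for compactly supported galaxies and relativistic star clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
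We study radial perturbations of compactly supported isotropic steady states of the Vlasov--Poisson and Einstein--Vlasov systems, with no central mass and no external field. We start from any Newtonian equilibrium of finite radius with a decreasing Lipschitz energy profile, such as a King model or a polytrope of exponent $1\le k<\frac72$. We prove that a sufficiently light halo reaching eleven times this radius removes all non-zero eigenvalues of the linearised operator. The same holds in general relativity when the speed of light is large. The perturbed gravitational field then converges in time average, and pointwise in time under a mild regularity assumption on the profile. Thus compactly supported, purely self-gravitating equilibria that Landau damp exist in both theories, and they are dense in the above Newtonian class.

The proof uses action-angle variables and an energy estimate for small denominators, following the approach of Had\v zi\'c and Moreno to BGK waves. Here the self-interaction is not small. We use instead that an eigenfunction must decouple from every resonant halo orbit, however light the halo is. This leads to an Abel equation with no non-trivial solution.
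\end{abstract}

\tableofcontents

\section{Introduction}

A collisionless stellar system is described by the gravitational Vlasov--Poisson (VP) system or, in general relativity, by the Einstein--Vlasov (EV) system. Both have many compactly supported steady states. Under standard assumptions, those that decrease with the particle energy are orbitally stable in the Newtonian theory~\cite{GR,LMR}, and linearly stable in the relativistic theory at small redshift~\cite{HR}. Since the work of Lynden-Bell~\cite{LB}, many of them have been expected to relax as well: the field of a perturbation should settle down through phase mixing. This is known as gravitational Landau damping.

For compactly supported equilibria, damping has been proved for light shells around a fixed point mass~\cite{HRSS,HS}, where self-gravity is a small perturbation. A galaxy held together by its own gravity has no such small parameter. It has been an open problem whether even one compactly supported galaxy of this kind damps, see~\cite[Section~1]{St}. We know of no example for the EV system either. In this paper we prove that such equilibria exist in both theories.

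We treat the two systems together, in spherical symmetry. Let $\ka=c^{-2}\ge0$, where $c$ is the speed of light, and write the metric as
\[
-c^2N^2\mathrm dt^2+e^{2\lambda}\mathrm dr^2+r^2\mathrm d\Omega^2,\qquad N=1+\ka U,\qquad e^{-2\lambda}=1-\frac{2\ka m}{r}.
\]
The distribution function $\mathfrak f$ depends on $t$, $r$, the canonical radial momentum $p$, and the squared angular momentum $L$. We put
\[
w=e^{-\lambda}p,\qquad |v|^2=w^2+\frac{L}{r^2},\qquad \gamma=\sqrt{1+\ka|v|^2},\qquad H=\gamma U+\frac{|v|^2}{1+\gamma},
\]
so that $1+\ka H=N\gamma$. With $\mathrm dv=\pi r^{-2}\mathrm dw\dd L$ and $m(t,0)=0$, the equations are
\begin{gather}
\pa_t\mathfrak f+\pa_pH\,\pa_r\mathfrak f-\pa_rH\,\pa_p\mathfrak f=0,\label{E:VLASOV}\\
\pa_rm=4\pi r^2\rho,\qquad \pa_rU=Ne^{2\lambda}\Big(\frac m{r^2}+4\pi\ka r\Pi\Big),\label{E:FIELD}\\
\rho=\int\gamma\,\mathfrak f\dd v,\qquad \Pi=\int\frac{w^2}{\gamma}\,\mathfrak f\dd v.\label{E:MOMENTS}
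\end{gather}
For $\ka=0$ this is the VP system. For $\ka>0$ it is the EV system in Schwarzschild coordinates; the remaining Einstein equations follow from these, see~\cite{Re}.

\subsection{Steady states}

We consider isotropic steady states $\mathfrak f=\Phi(E)$, where $E$ is the time-independent Hamiltonian $H$. We normalise them by $U(0)=0$. For $\ka>0$ a constant rescaling of $t$ restores the usual normalisation at infinity.

A \emph{profile} is a Lipschitz function $\Phi:[0,\infty)\to[0,\infty)$ with a cut-off energy $E_1>0$. This means that $\Phi=0$ on $[E_1,\infty)$ and that $-\Phi'$ has a positive essential infimum on each compact subset of $[0,E_1)$. We write $\chi=\sqrt{-\Phi'}$.

\emph{The core.} We fix a profile $\Phi_0$, with cut-off $E_0$, whose Newtonian steady state has a finite radius $R_0$. Its potential $U_0$ is strictly increasing and $U_0(R_0)=E_0$. If $M_0$ is its mass, then $U_0=U_0(\infty)-M_0/r$ for $r\ge R_0$. We call this steady state the core. The main examples, for any $E_0>0$, are the King models and the polytropes~\cite{BFH,RR13}:
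\[
\Phi_0=(e^{E_0-E}-1)_+,\qquad \Phi_0=(E_0-E)_+^k,\quad 1\le k<\tfrac72.
\]

\emph{The halo.} Fix $R_*\ge11R_0$, $\Lambda>0$ and $\alpha>1$. A pair $(\Phi,\ka)$, where $\Phi$ is a profile with cut-off $E_1$, is \emph{$\delta$-admissible} if
\begin{enumerate}
\item[($\Phi1$)] (\emph{Extent}) $U_0(11R_0)\le E_1\le U_0(R_*)$;
\item[($\Phi2$)] (\emph{Vacuum boundary}) $-\Phi'(E)\le\Lambda(E_1-E)^\alpha$ for a.e.\ $E<E_1$;
\item[($\Phi3$)] (\emph{Light halo and weak field}) $\|\Phi'-\Phi_0'\|_{L^1}+\ka\le\delta$.
\end{enumerate}
For small $\delta$, such a pair defines a regular, self-consistent steady state of radius $R_1<\frac32R_*$ (Lemma~\ref{L:STEADY}).

From now on $U,N,\lambda,m,\rho,\Pi$ refer to the steady state under consideration. This is either a $\delta$-admissible state with $\delta$ small or the core itself, in which case $E_1=E_0$. Constants in $\lesssim$, $\simeq$ and $O(\cdot)$ depend only on $\Phi_0,R_*,\Lambda,\alpha$.

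\subsection{Linearisation}

Let $\Omega=\{E<E_1\}$ and $\Gamma=1+\ka E=N\gamma$. The steady flow preserves the measure
\[
\mathrm d\nu=4\pi^2\mathrm dr\dd p\dd L=e^\lambda\mathrm dx\dd v.
\]
Its generator $\D=\pa_pE\,\pa_r-\pa_rE\,\pa_p$ is skew-adjoint on $L^2(\Omega)=L^2(\Omega,\nu)$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of this space, and $\|\cdot\|_2$ for the $L^2(\R^3)$-norm of a function of $r$.

For a perturbation $f\in L^2(\Omega)$, define $\rho_f$ and $\Pi_f$ by~\eqref{E:MOMENTS} in the steady metric. Set
\begin{gather}
M_f(R)=\int_{\{r<R\}}\Gamma f\dd\nu,\qquad F_f=\frac{M_f}{r^2},\label{E:MF}\\
u_f'=bF_f+4\pi\ka re^{2\lambda}\Pi_f,\qquad u_f(\infty)=0,\label{E:UF}\\
h_f=\Gamma u_f-\ka\frac{e^\lambda w^2}{\gamma r}M_f.\label{E:HF}
\end{gather}
The coefficient $b(r)=1+O(\ka)$ is given in~\eqref{E:B}. The first variations of $m$, $U$ and $H$ are $e^{-\lambda}M_f/N$, $Nu_f$ and $h_f$; see Appendix~\ref{A:SPECTRAL}. When $\ka=0$, $h_f=u_f$ is the Newtonian potential of $f$ and $F_f=u_f'$. Writing $f=\chi(E)g$, the linearised system is
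\begin{equation}\label{E:LIN}
\pa_tg+\Lop g=0,\qquad \Lop=\D(1+\K),\qquad \K g=\chi h_{\chi g}.
\end{equation}

Let $P$ subtract from a function its average over each radial orbit. Put
\[
\Hs=\operatorname{ran}P=(\ker\D)^\perp,\qquad S=P(1+\K)|_\Hs .
\]
We measure the perturbed field by
\[
|f|_*=\|F_f\|_2+\|M_f/r\|_{\infty}+\|u_f\|_{\infty},
\]
which controls the perturbation of both metric coefficients uniformly in $r$. We also use
\[
\Nn(f)=\|F_f\|_2+\ka\|r\rho_f\|_2+\ka\|r\Pi_f\|_2 .
\]
The following facts are proved in Appendix~\ref{A:SPECTRAL}.

\begin{lemma}\label{L:SPECTRAL}
\begin{enumerate}
\item[(a)] We have $\|\rho_f\|_2+\|\Pi_f\|_2+|f|_*\lesssim\|f\|$ and $|M_f(r)|\lesssim\min\{r,1\}^{3/2}\|f\|$. If $f_j\rightharpoonup0$, then $|f_j|_*\to0$.
\item[(b)] $\K$ is compact and self-adjoint, and $\D\K$ is bounded.
\item[(c)] For $k\in\dom\D$ we have $F_{\chi\D k}=4\pi N^2\int\chi wk\dd v$.
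\item[(d)] $S\ge\frac14-C\ka$. On $\Hs$ the operator $\Lop=\D S$ has a bounded inverse and is skew-adjoint for the inner product $(S\,\cdot,\cdot)$.
\item[(e)] If $g_j\rightharpoonup0$ and $\|\D g_j\|$ is bounded, then $\Nn(\chi g_j)\to0$.
\end{enumerate}
\end{lemma}

\subsection{Main results}

\begin{theorem}[Absence of eigenvalues]\label{T:MAIN}
For every core and every $R_*\ge11R_0$, $\Lambda>0$, $\alpha>1$, there is a $\delta>0$ such that for every $\delta$-admissible steady state the operator $\Lop$ has no non-zero eigenvalue.
\end{theorem}

This covers eigenvalues embedded in the essential spectrum as well as eigenvalues in its gaps. No relation is required between $\ka$ and the mass of the halo.

\begin{theorem}[Landau damping]\label{T:DAMP}
Consider a steady state as in Theorem~\ref{T:MAIN}. For $g_{\rm in}\in L^2(\Omega)$ put $g(t)=e^{-t\Lop}g_{\rm in}$ and
\[
g_\infty=\bar g-S^{-1}P\K\bar g,\qquad \bar g=(1-P)g_{\rm in}.
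\]
Then $\Lop g_\infty=0$ and the following hold.
\begin{enumerate}
\item[(a)] $\displaystyle\lim_{t\to\infty}\frac1t\int_0^t|\chi(g(t')-g_\infty)|_*\dd t'=0$.
\item[(b)] If $\chi\in H^1(0,\infty)$, then $g(t)\rightharpoonup g_\infty$ and $|\chi(g(t)-g_\infty)|_*\to0$ as $t\to\infty$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Damped equilibria are dense]\label{C:DENSE}
Let $\Phi_0$ be any core and $E_1=U_0(11R_0)$.
\begin{enumerate}
\item[(a)] For all small $\eps>0$ and $\ka\ge0$, Theorems~\ref{T:MAIN} and~\ref{T:DAMP}(a) apply to $\Phi=\Phi_0+\eps(E_1-E)_+^3$. If $\Phi_0$ is a polytrope with $2<k<\frac72$, so does Theorem~\ref{T:DAMP}(b).
\item[(b)] $\Phi_0$ is a limit in $W^{1,1}$ of $C^\infty$ profiles whose steady states, for all small $\ka\ge0$, have compact support and damp as in Theorem~\ref{T:DAMP}(b).
\end{enumerate}
\end{corollary}

\begin{remark}
The core itself need not damp. Undamped oscillations are observed numerically around King models that are not too concentrated~\cite{St}; see also~\cite{RR18}. By Corollary~\ref{C:DENSE}, no such linear mode survives the addition of an arbitrarily light halo.
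\end{remark}

\begin{remark}[Scope]
We do not decide which unmodified King models or polytropes damp. We treat only radial perturbations and obtain no decay rate. The constant $\delta$ is not explicit, and the relativistic states are in the weak-field regime. The number $11$ is not optimised.
\end{remark}

The closest results are those of Had\v zi\'c, Rein, Schrecker and Straub~\cite{HRSS} and of Had\v zi\'c and Schrecker~\cite{HS}. The first proves time-averaged damping for shells with a single value of $L$. The second allows a range of $L$ and obtains algebraic rates. Both require a fixed point mass that dominates the mass of the shell. Weder~\cite{We} proves decay of the force around plane-symmetric equilibria for data in the absolutely continuous subspace, without excluding the rest of the spectrum. Criteria for oscillating modes in the spectral gap go back to Mathur~\cite{Ma} and are developed in~\cite{HRS,Ku}. Phase mixing near vacuum in an external Kepler field is studied in~\cite{CL}.

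\emph{The relativistic problem.} Linear stability is known at small redshift~\cite{HR} and for light shells around a black hole~\cite{GRS}, and it fails at large redshift~\cite{HLR}. These results do not give decay. Eo~\cite{Eo} studies nonlinear phase mixing near the Schwarzschild spacetime. To our knowledge, Theorem~\ref{T:DAMP} is the first damping result around a non-vacuum, singularity-free static solution of the asymptotically flat EV system.

\subsection{Proof strategy}

Our starting point is the method used by Had\v zi\'c and Moreno~\cite{HM} for BGK waves, which builds on~\cite{HRSS}. In action-angle variables $\D=\om\pa_\theta$, and an eigenfunction with eigenvalue $i\sigma$ satisfies
\[
\hat g_n=-\frac{\om}{\om-\sigma/n}\,\chi\,\hat h_n,
\]
where the hat denotes Fourier coefficients in $\theta$. They note that $\hat h_n$ vanishes at resonances. They then use the monotonicity of the period to trade the small denominator for one action derivative of the field, and bound the field energy by a small multiple of itself. Three difficulties arise in our setting.

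\emph{1. The period function.} There is no explicit background from which to inherit monotonicity. We label an orbit by its squared turning radii and differentiate along their common dilation. The period is monotone in this direction because the density decreases outwards. This derivative is also regular at circular orbits. We can therefore use Hardy's inequality in place of the logarithmic integration by parts of~\cite{HM}, and we obtain $\|g\|\lesssim\|F_f\|_2\lesssim\|g\|/|\sigma|$.

\emph{2. No smallness.} These bounds give compactness but no contradiction. As the halo mass tends to zero, eigenfunctions converge to an eigenfunction of the core, whose potential vanishes for $r\ge R_0$. The condition $\hat h_n=0$ does not involve the mass of the halo, so it survives in the limit. The resonant halo orbits have pericentres at every radius of the core, and an Abel equation forces the potential to vanish. This is analogous to the removal of embedded eigenvalues by the Fermi golden rule~\cite{AHS}, and the last step is in the spirit of Cormack's inversion~\cite{Co}.

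\emph{3. Pointwise decay.} The RAGE theorem gives decay only in time average. We improve this with one commutator. That one commutator can suffice is known from Gol\'enia and Mandich~\cite{GM}; see also~\cite{GLS}. We give a direct argument for our operator.

\medskip
\noindent\textbf{Plan of the paper.} Section~\ref{S:AA} describes the action-angle variables and estimates the field in them. Theorem~\ref{T:MAIN} is proved in Section~\ref{S:ABSENCE}, and Theorem~\ref{T:DAMP} and Corollary~\ref{C:DENSE} in Section~\ref{S:DAMP}. Appendix~\ref{A:PERIOD} constructs the steady states and the coordinates. Appendix~\ref{A:SPECTRAL} derives the linearised system and proves Lemma~\ref{L:SPECTRAL}.

\section{Action-angle variables and the period function}\label{S:AA}

Put
\[
s=r^2,\quad q=rw,\quad \bar m=\frac m{r^3},\quad A=4R_*^2,\quad Q=(0,A)\times(0,1)\times(\R/2\pi\mathbb Z).
\]
Square brackets denote divided differences. The next theorem is proved in Appendix~\ref{A:PERIOD}.

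\begin{theorem}\label{T:AA}
For the core, and for every $\delta$-admissible steady state with $\delta$ small, there is a map $Q\ni(a,z,\theta)\mapsto(r,w,L)$ with the following properties.
\begin{enumerate}
\item[(a)] Up to null sets, it is a bijection from $\{E<E_1\}\subset Q$ onto $\Omega$, and the former set stays away from $a=A$. Moreover
\[
\D=\om\,\pa_\theta,\qquad \mathrm d\nu=Ja^2z\dd a\dd z\dd\theta .
\]
Here $E,\om,J$ are $C^1$ functions of $(a,z)\in[0,A]\times[0,1]$, and
\begin{equation}\label{E:MON}
\om\simeq J\simeq\pa_aE\simeq-\pa_a\om\simeq1 .
\end{equation}
\item[(b)] The functions $r,q$ are $C^1$ on $Q$. In $\theta$, $r$ is even and $q$ is odd, with $q>0$ for $0<\theta<\pi$. We have
\begin{gather}
r\lesssim1,\qquad |v|^2\lesssim a,\qquad |\pa_ar|\lesssim a^{-1/2},\qquad |\pa_aq|+|\D q|\lesssim1,\label{E:DER}\\
\D^2q=-\big(\bar m+4\pi\rho+O(\ka)\big)q.\label{E:STURM}
\end{gather}
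\item[(c)] As $\delta\to0$, the functions $E,\om,J,r$ converge uniformly on $Q$ to those of the core.
\item[(d)] For the core, the orbit $(a,z)$ has turning points $s_\pm=a(1\pm z)$. With $W(s)=2sU_0$,
\[
2E=W[s_-,s_+],\qquad \dot s^2=4(s-s_-)(s_+-s)W[s_-,s,s_+],
\]
and $W[\cdot,\cdot,\cdot]$ is positive and $C^1$. The period $T(s_-,s_+)=2\pi/\om$ is $C^1$, and $\pa_{s_\pm}T>0$, $\pa_{s_\pm}E>0$. Finally,
\[
T(R_0^2,R_0^2)=\frac{2\pi}{\om_0},\qquad \om_0:=\sqrt{M_0/R_0^3}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Monotonicity of $T$ along the circular orbits and along the radial orbits is shown in~\cite[Lemmas 3.14 and 3.15]{Ku}. These are the lines $z=0$ and $z=1$. We make no claim about $\pa_ET$ at fixed $L$.
\end{remark}

We extend elements of $L^2(\Omega)$ by zero to $Q$. Formula~\eqref{E:HF} defines $h_f$ as a bounded continuous function on all of $Q$.

\begin{lemma}\label{L:FIELD}
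Let $f\in L^2(\Omega)$, and let $\zeta\in H^1(0,\infty)$ vanish on $[E_1,\infty)$. Then
\[
\|\D h_f\|\lesssim\Nn(f),\qquad \|\zeta(E)h_f\|+\|\pa_a(\zeta(E)h_f)\|\lesssim\|\zeta\|_{H^1}\Nn(f),
\]
where $\pa_a$ is the weak derivative on $Q$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:SPECTRAL}(a) and density, we may take $f$ continuous with compact support in $\Omega\cap\{r>0\}$. Then $u_f$ and $M_f$ are $C^1$. Write
\[
h_f=\Gamma u_f-\ka\Gamma^{-1}q^2\psi,\qquad \psi=Ne^\lambda M_f/r^3,
\]
and let $G=|F_f|+\ka r|\rho_f|+\ka r|\Pi_f|$. Since $M_f'=4\pi r^2Ne^\lambda\rho_f$, we have
\[
|u_f'|+\ka r|\psi|+\ka r^2|\psi'|\lesssim G\quad\text{for }r\le R_1.
\]
Using~\eqref{E:DER} and $|q|\lesssim r$, we find on $\Omega$ that
\[
|h_f|\lesssim|u_f|+G,\qquad|\D h_f|\lesssim G,\qquad|\pa_ah_f|\lesssim|u_f|+a^{-1/2}G .
\]
At fixed $x$ we have $|v|\lesssim1$ and $\mathrm dv\lesssim\mathrm dE$ for functions of $E$. Hence
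\[
\int a^{-1}\dd v\lesssim\int_{|v|\lesssim1}|v|^{-2}\dd v\lesssim1,\qquad \int|\zeta'(E)|^2\dd v\lesssim\|\zeta\|_{H^1}^2 .
\]
Finally $\|G\|_2\lesssim\Nn(f)$, and $\|u_f\|_{L^2(|x|<R_1)}\lesssim\|u_f'\|_2\lesssim\Nn(f)$ by Hardy's inequality in $\R^3$. Both claims follow.
\end{proof}

\section{Absence of eigenvalues}\label{S:ABSENCE}

Consider a $\delta$-admissible steady state, and suppose that $\Lop g=i\sigma g$ with $g\ne0$ and $\sigma\ne0$. Then $g\in\operatorname{ran}\D\subset\Hs$, so $\sigma$ is real by Lemma~\ref{L:SPECTRAL}(d). Put $f=\chi g$ and $h=h_f$. We write $\hat g_n(a,z)=\frac1{2\pi}\int ge^{-in\theta}\dd\theta$, so that $\hat g_0=0$. The next lemma is the counterpart of~\cite[Lemma~3.1]{HM}.

\begin{lemma}\label{L:FOURIER}
For every $n\neq0$,
\begin{equation}\label{E:FOURIER}
(n\om-\sigma)\hat g_n=-n\om\chi\hat h_n\quad\text{a.e.}
\end{equation}
Moreover, $\hat h_n(a,z)=0$ at every point of $(0,A)\times(0,1)$ where $n\om=\sigma$ and $E<E_1$.
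\end{lemma}

\begin{proof}
Identity~\eqref{E:FOURIER} is the eigenvalue equation in Fourier variables. Suppose that $\hat h_n\ne0$ at a point as above. Since $\hat h_n$ is continuous and $\chi$ is locally bounded below, $|\hat g_n|\ge c\,|\om-\sigma/n|^{-1}$ nearby for some $c>0$. By~\eqref{E:MON}, this is not square integrable.
\end{proof}

\subsection{Energy estimates}

\begin{proposition}\label{P:ENERGY}
If $\delta$ is small, then $\|g\|\lesssim\|F_f\|_2\lesssim|\sigma|^{-1}\|g\|$.
\end{proposition}

\begin{proof}
Let $\zeta(E)=(E_1-E)_+^{\alpha/2}$. By ($\Phi2$) we have $\chi\lesssim\zeta$, and $\|\zeta\|_{H^1}\lesssim1$ since $\alpha>1$. Fix $n\ne0$ and set
\[
\phi(a)=\zeta(E(a,z))\,\hat h_n(a,z).
\]
This function is bounded and continuous, and it vanishes near $a=A$. By Lemma~\ref{L:FIELD}, $a\phi'\in L^2(0,A)$ for a.e.\ $z$. For such $z$ we have $a\phi\in H^1_0(0,A)$ and $\int|(a\phi)'|^2\dd a=\int a^2|\phi'|^2\dd a$.

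By~\eqref{E:MON}, there is at most one $a_*\in(0,A)$ with $\om(a_*,z)=\sigma/n$. If it exists, then $\phi(a_*)=0$. This follows from Lemma~\ref{L:FOURIER} when $E(a_*,z)<E_1$, and from $\zeta=0$ otherwise. Let $d(a)$ be the distance from $a$ to the set consisting of $0$, $A$ and, if it exists, $a_*$. In both cases~\eqref{E:MON} gives
\[
|\om(a,z)-\sigma/n|\gtrsim d(a),
\]
uniformly in $n$, $z$ and $\sigma$. By~\eqref{E:FOURIER} and the one-dimensional Hardy inequality,
\[
\int_0^A|\hat g_n|^2a^2\dd a\lesssim\int_0^A\frac{|a\phi|^2}{d(a)^2}\dd a\le4\int_0^Aa^2|\phi'|^2\dd a .
\]
We integrate against $z\dd z$ and sum over $n$. Plancherel's theorem and Lemmas~\ref{L:FIELD} and~\ref{L:SPECTRAL}(a) yield
\[
\|g\|\lesssim\|\pa_a(\zeta h)\|\lesssim\Nn(f)\lesssim\|F_f\|_2+\ka\|g\| .
\]
The last term is absorbed for small $\ka$, which proves the first bound.

For the second, apply Lemma~\ref{L:SPECTRAL}(c) to $i\sigma f=\chi\D(g+\K g)$. This gives
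\[
i\sigma F_f=4\pi N^2\int\chi w(g+\K g)\dd v,
\]
and the right-hand side has $L^2(\R^3)$-norm $\lesssim\|g\|$.
\end{proof}

\subsection{Resonant orbits in the halo}

In this subsection all orbits are those of the core potential $U_0$. They include orbits with $E>E_0$, which the core does not populate.

\begin{proposition}\label{P:ABEL}
Let $\sigma\in\R$ with $|\sigma|\ge\om_0/4$. Let $u=u(r)$ be continuous on $[0,\infty)$ and vanish for $r\ge R_0$. Suppose that $\hat u_n(a,z)=0$ whenever $n\om(a,z)=\sigma$ and $E(a,z)<U_0(11R_0)$. Then $u\equiv0$.
\end{proposition}

\begin{proof}
\emph{Step 1. A resonant orbit for each pericentre.} Put $s_0=R_0^2$ and $T_0=2\pi/\om_0$. Choose the integer $n$ of least modulus such that $T_*:=2\pi n/\sigma>T_0$. Then
\[
T_0<T_*\le T_0+2\pi/|\sigma|\le5T_0 .
\]
Let $0<x\le s_0$. By Theorem~\ref{T:AA}(d), $T(x,s_0)\le T_0<T_*$.

On the orbit with turning points $x$ and $100s_0$, we have $\ddot r\ge-M_0/(25R_0^2)$ as long as $r\ge5R_0$. The fall from $10R_0$ to $5R_0$ therefore takes a time at least $\sqrt{250}/\om_0$. Hence
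\[
T(x,100s_0)\ge\sqrt{1000}/\om_0>10\pi/\om_0\ge T_* .
\]
So there is a unique $s_+(x)\in(s_0,100s_0)$ with $T(x,s_+(x))=T_*$. It is $C^1$ in $x$ by the implicit function theorem.

The orbit $(x,s_+(x))$ satisfies $a<A$ and $n\om=\sigma$. Since $W=2(sU_0(\infty)-M_0\sqrt s)$ for $s\ge s_0$, its energy obeys
\[
E<\tfrac12W[s_0,100s_0]=U_0(\infty)-\frac{M_0}{11R_0}=U_0(11R_0).
\]
Thus $\hat u_n=0$ on each of these orbits.

\emph{Step 2. The Abel equation.} Fix $x_1\in(0,s_0)$. On the triangle $x_1\le x\le s\le s_0$, the function
\[
\ell(s,x)=\big((s_+(x)-s)\,W[x,s,s_+(x)]\big)^{-1/2}
\]
is positive and $C^1$. The time from the pericentre $x$ to $s$ is
\[
t(s,x)=\frac12\int_x^s\frac{\ell(s',x)}{\sqrt{s'-x}}\dd s'=\sqrt{s-x}\int_0^1\ell\big(x+\xi^2(s-x),x\big)\dd\xi .
\]
Hence $t^2$ is $C^1$, and so is $K(s,x)=\ell(s,x)\cos(\sigma t(s,x))$. Also $K(x,x)>0$.

On these orbits $n\theta=\sigma t$, and $r$ is even in $t$. Regarding $u$ as a function of $s$, the condition $\hat u_n=0$ therefore reads
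\[
\int_x^{s_0}\frac{K(s,x)}{\sqrt{s-x}}\,u(s)\dd s=0,\qquad x_1\le x\le s_0 .
\]
Multiply by $(x-x')^{-1/2}$ and integrate over $x\in(x',s_0)$. We get
\[
\int_{x'}^{s_0}K_1(s,x')u(s)\dd s=0,\qquad K_1(s,x')=\int_0^1\frac{K(s,x'+\xi(s-x'))}{\sqrt{\xi(1-\xi)}}\dd\xi .
\]
The kernel $K_1$ is $C^1$, and $K_1(x',x')=\pi K(x',x')>0$. Differentiating in $x'$ gives $|u(x')|\le C\int_{x'}^{s_0}|u|\dd s$ on $[x_1,s_0]$. By Gronwall's inequality $u=0$ there, and $x_1$ was arbitrary.
\end{proof}

\subsection{Proof of the main theorem}

Suppose that Theorem~\ref{T:MAIN} fails. Then there are $\delta_j$-admissible states with $\delta_j\to0$, and eigenfunctions $g_j$ with $\|g_j\|=1$ and eigenvalues $i\sigma_j\ne0$. Put $f_j=\chi_jg_j$ and $h_j=h_{f_j}$. In this proof $E^j,\om_j,J_j,r_j$ denote the functions on $Q$ for the $j$-th state, and $E,\om,J,r$ those for the core.

By Proposition~\ref{P:ENERGY},
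\begin{equation}\label{E:LOWER}
\|F_{f_j}\|_2\gtrsim1,\qquad|\sigma_j|\lesssim1 .
\end{equation}
Along a subsequence, $\sigma_j\to\sigma$ and $g_j\rightharpoonup g$ in $L^2(Q,a^2z\dd a\dd z\dd\theta)$. The limit satisfies $\hat g_0=0$.

\emph{Step 1. The fields converge strongly.} Since $|\chi_j-\chi_0|^2\le|\Phi_j'-\Phi_0'|$, we have $\chi_j\to\chi_0$ in $L^2(0,\infty)$. Moreover $E^j\to E$ uniformly and $\pa_aE^j\simeq1$. Approximating $\chi_0$ by continuous functions, we deduce that $\chi_j(E^j)\to\chi_0(E)$ in $L^2(Q)$. These functions are also uniformly bounded.

Let $g^0$ be the restriction of $g$ to $\{E<E_0\}$, and put $f=\chi_0g^0$. The level sets of $r$ are null in $Q$. By Theorem~\ref{T:AA}(c) we may therefore pass to the limit in~\eqref{E:MF}, and $M_{f_j}(R)\to M_f(R)$ for every $R$.

By Lemma~\ref{L:SPECTRAL}(a), $|F_{f_j}(R)|\lesssim\min\{R^{-1/2},R^{-2}\}$. Dominated convergence gives $F_{f_j}\to F_f$ both in $L^2(\R^3)$ and in $L^1(0,\infty)$. Since $\ka_j\to0$, it follows from~\eqref{E:UF} and~\eqref{E:HF} that
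\begin{equation}\label{E:HCONV}
h_j\to u_f(r)\quad\text{uniformly on }Q .
\end{equation}
Here $u_f$ is the Newtonian potential of $f$. By~\eqref{E:LOWER}, $u_f'=F_f\ne0$, and so $g^0\ne0$. Finally, $f$ is supported in the core and has zero total mass, because $\hat g_0=0$. Hence $u_f=0$ for $r\ge R_0$.

\emph{Step 2. The frequency is not small.} Passing to the weak limit in~\eqref{E:FOURIER} gives
\[
(n\om-\sigma)\hat g_n=-n\om\chi_0\widehat{(u_f)}_n .
\]
Thus $\D Sg^0=i\sigma g^0$, where $\D$ and $S$ are now the operators of the core. Orbits with $E<E_0$ have $s_\pm\le R_0^2$, so $\om\ge\om_0$ on them by Theorem~\ref{T:AA}(d). Lemma~\ref{L:SPECTRAL}(d) with $\ka=0$ yields
\[
|\sigma|\,\|g^0\|=\|\D Sg^0\|\ge\om_0\|Sg^0\|\ge\tfrac14\om_0\|g^0\| .
\]
Therefore $|\sigma|\ge\om_0/4$.

\emph{Step 3. The resonance conditions survive.} Let $(a,z)\in(0,A)\times(0,1)$ satisfy $n\om(a,z)=\sigma$ and $E(a,z)<U_0(11R_0)$. Since $\pa_a\om<0$ and $\om_j\to\om$ uniformly, there are $a_j\to a$ with $n\om_j(a_j,z)=\sigma_j$ for large $j$. By ($\Phi1$), $E^j(a_j,z)$ is eventually below the cut-off of $\Phi_j$. Lemma~\ref{L:FOURIER} gives $\widehat{(h_j)}_n(a_j,z)=0$, and~\eqref{E:HCONV} then gives $\widehat{(u_f)}_n(a,z)=0$.

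Proposition~\ref{P:ABEL} now implies $u_f\equiv0$, which contradicts Step~1. \qed

\section{Landau damping}\label{S:DAMP}

\begin{proof}[Proof of Theorem~\ref{T:DAMP}]
By Lemma~\ref{L:SPECTRAL}(b), $\Lop$ is a bounded perturbation of $\D$. It therefore generates a group on $L^2(\Omega)$, and $g_\infty\in\dom\D$. Since $P(1+\K)g_\infty=0$, we have $\Lop g_\infty=0$. Also $g_{\rm in}-g_\infty\in\Hs$, so we may assume that $g_{\rm in}\in\Hs$ and $g_\infty=0$.

On $\Hs$ the group is unitary for $(S\,\cdot,\cdot)$, and $\Lop$ has no eigenvalues by Theorem~\ref{T:MAIN} and Lemma~\ref{L:SPECTRAL}(d). By the RAGE theorem~\cite{CFKS}, for every compact operator $\mathcal C$ from $\Hs$ into a Banach space,
\begin{equation}\label{E:RAGE}
\lim_{t\to\infty}\frac1t\int_0^t\|\mathcal Ce^{\pm t'\Lop}k\|\dd t'=0,\qquad k\in\Hs .
\end{equation}
Together with Lemma~\ref{L:SPECTRAL}(a), this proves part (a).

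We turn to (b). By Lemma~\ref{L:SPECTRAL}(e), the map $k\mapsto(F_f,\ka r\rho_f,\ka r\Pi_f)$, with $f=\chi\Lop^{-1}k$, is compact from $\Hs$ into $L^2(\R^3)^3$. Hence~\eqref{E:RAGE} also gives
\begin{equation}\label{E:RAGE2}
\lim_{t\to\infty}\frac1t\int_0^t\Nn(\chi e^{\pm t'\Lop}k)\dd t'=0,\qquad k\in\Hs\cap\dom\D .
\end{equation}

\emph{Step 1. Propagation of one derivative.} Let $X$ be the space of $k\in\Hs$ whose extension by zero to $Q$ has $\pa_ak\in L^2(Q,\nu)$. Let $Y=X\cap\dom\D$. Both spaces carry their graph norms, and $Y$ is dense in $\Hs$. Lemma~\ref{L:FIELD} with $\zeta=\chi$ shows that
\begin{equation}\label{E:KY}
\|P\K k\|_Y\le C\Nn(\chi k)\le C\|k\| .
\end{equation}
In this proof constants may depend on $\|\chi\|_{H^1}$.

Since $\pa_ae^{-t\D}k=e^{-t\D}(\pa_ak-t\,\pa_a\om\,\pa_\theta k)$, the operators $e^{-t\D}$ form a strongly continuous group on $Y$. Let $k(t)=e^{-t\Lop}k_0$ with $k_0\in Y$. Then $k\in C^1(\R;\Hs)$ and $\pa_t(Sk)+\D Sk=P\K\pa_tk$. Duhamel's formula and~\eqref{E:KY} give $Sk\in C(\R;Y)$. Hence $k=Sk-P\K k\in C(\R;Y)$.

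\emph{Step 2. The commutator.} Fix $\eps>0$. By~\eqref{E:MON}, there is a smooth function $\xi$ on $[0,A]\times[0,1]$ such that $\vartheta=\xi\,\pa_a\om/\om$ satisfies $|\vartheta-1|\le\eps$. Put
\[
B=\xi\pa_a,\qquad B^\dagger k=-(Ja^2)^{-1}\pa_a(Ja^2\xi k).
\]
For $k\in X$, Hardy's inequality gives $\|k/a\|\lesssim\|\pa_ak\|$. Consequently $ak\in H^1_0(0,A)$ for a.e.\ $(z,\theta)$. It follows that $B,B^\dagger:X\to\Hs$ are bounded, and that $(Bk,l)=(k,B^\dagger l)$ for $k,l\in X$. The operator $\D^{-1}=\om^{-1}\pa_\theta^{-1}$ is bounded on $X$, and
\begin{equation}\label{E:COMM}
B\D^{-1}k=\D^{-1}(Bk-\vartheta k).
\end{equation}

Take $g_{\rm in},k_0\in Y$ and $t>0$. Define
\[
k(t')=e^{-(t'-t)\Lop}k_0,\qquad I(t')=\big(g(t'),B\D^{-1}k(t')\big).
\]
As $\pa_{t'}\D^{-1}k=-Sk$, Step~1 shows that $\D^{-1}k\in C^1(\R;X)$. So $I$ is $C^1$, and by~\eqref{E:COMM}
\begin{align*}
I'&=(Sg,Bk-\vartheta k)-(g,BSk)\\
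&=-(Sg,\vartheta k)+(B^\dagger P\K g,k)-(g,BP\K k).
\end{align*}

\emph{Step 3. Conclusion.} The quantity $(Sg(t'),k(t'))$ does not depend on $t'$ and equals $(Sg(t),k_0)$. The endpoint values
\[
I(t)=(g(t),B\D^{-1}k_0),\qquad I(0)=(B^\dagger g_{\rm in},\D^{-1}k(0))
\]
are bounded uniformly in $t$. Integrating $I'$ over $[0,t]$ and using~\eqref{E:KY}, we obtain
\[
|(Sg(t),k_0)|\le C\eps+\frac{C_\eps}t+\frac{C_\eps}t\int_0^t\Big(\Nn(\chi e^{-t'\Lop}g_{\rm in})+\Nn(\chi e^{t'\Lop}k_0)\Big)\dd t' .
\]
The constants depend on $g_{\rm in}$ and $k_0$, but $C$ does not depend on $\eps$. Let $t\to\infty$, using~\eqref{E:RAGE2}, and then let $\eps\to0$. We find that $(Sg(t),k_0)\to0$.

Since $Y$ is dense, $S$ is invertible and the group is bounded, $g(t)\rightharpoonup0$ for every $g_{\rm in}\in\Hs$. Lemma~\ref{L:SPECTRAL}(a) gives $|\chi g(t)|_*\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:DENSE}]
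Take $R_*=11R_0$ and $\alpha=2$. In (a), condition ($\Phi2$) holds with one $\Lambda$ for all $\eps\le1$, and $\|\Phi'-\Phi_0'\|_{L^1}\to0$ as $\eps\to0$. Moreover $\chi^2=\chi_0^2+3\eps(E_1-E)_+^2$. So $\chi\in H^1$ if $\chi_0\in H^1$, which is the case for polytropes with $k>2$.

For (b), choose smooth, uniformly bounded functions $\chi_\eps$, supported in $[0,\frac12(E_0+E_1)]$, with $\chi_\eps\to\chi_0$ in $L^2$. Let $\psi(E)=e^{-1/(E_1-E)}$ for $E<E_1$, and $\psi=0$ otherwise. Then
\[
\Phi(E)=\int_E^\infty(\chi_\eps^2+\eps\psi^2)\dd E'
\]
is a smooth profile. It satisfies ($\Phi2$) with a fixed $\Lambda$, it converges to $\Phi_0$ in $W^{1,1}$, and $\sqrt{-\Phi'}$ is Lipschitz.
\end{proof}

\appendix

\section{Proof of Theorem~\ref{T:AA}}\label{A:PERIOD}

\begin{lemma}\label{L:STEADY}
For small $\delta$, every $\delta$-admissible pair defines a steady state of radius $R_1<\frac32R_*$, with $U$ strictly increasing and $\rho$ non-increasing. As functions of $s\in[0,3A]$, we have $U\in C^3$ and $\bar m,\rho,\Pi\in C^2$, also for the core. As $\delta\to0$, these functions converge in these norms to those of the core, uniformly over admissible pairs.
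\end{lemma}

\begin{proof}
For given $U\ge0$, the set $\{v:E<E'\}$ is the ball
\[
|v|^2<(E'-U)\big(2+\ka(E'+U)\big)/N^2 .
\]
Writing $\Phi(E)=\int_E^\infty\chi^2$, we get $\rho=G_1(U)$ and $\Pi=G_2(U)$, where
\[
G_i(U)=\int\chi(E')^2(E'-U)_+^{3/2}k_i(\ka,E',U)\dd E'
\]
with smooth $k_i$. The function $G_1$ is non-increasing, because $E$ increases with $U$.

The functions $\chi^2$ are uniformly bounded and converge to $\chi_0^2$ in $L^1$, hence in $L^3$. Since $x_+^{-1/2}\in L^{3/2}_{\rm loc}$, the $G_i$ are $C^2$ and converge in $C^2_{\rm loc}$ as $\delta\to0$. Equations~\eqref{E:FIELD} become
\begin{equation}\label{E:ODE}
\frac{\mathrm dU}{\mathrm ds}=\frac{(1+\ka U)(\bar m+4\pi\ka G_2(U))}{2(1-2\ka s\bar m)},\qquad \bar m(s)=4\pi\int_0^1G_1(U(x^2s))\,x^2\dd x,
\end{equation}
with $U(0)=0$. This is a Volterra equation with a locally Lipschitz nonlinearity. Picard iteration and Gronwall's inequality give, for small $\delta$, a solution on $[0,3A]$ that converges uniformly to $U_0$. The equation and its first two derivatives upgrade this to convergence in $C^3$.

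The right-hand side of~\eqref{E:ODE} is positive. Since $U_0(\frac32R_*)>U_0(R_*)\ge E_1$, the potential $U$ reaches $E_1$ at a radius $R_1<\frac32R_*$. Beyond $R_1$ the solution is the vacuum Kepler or Schwarzschild field.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:AA}]
\emph{Step 1. The orbit equation.} Put
\[
y=s/N^2,\qquad V=2U+\ka U^2,\qquad \En=2E+\ka E^2,
\]
so that $N^2=1+\ka V$ and $\Gamma^2=1+\ka\En$. Since $y=s+O(\ka)$ in $C^3$, we can use $y\in[0,2A]$ as the radial coordinate. Define
\[
W(y)=yV,\qquad \beta(y)=e^\lambda N^{-2}\frac{\mathrm ds}{\mathrm dy}.
\]
Then $W\in C^3$, $W(0)=W'(0)=0$, and $\beta=1+O(\ka)$ in $C^2$. From $\gamma=\Gamma/N$ we get $N^2|v|^2=\En-V$. Together with $\dot r=Ne^{-\lambda}w/\gamma$, this gives
\begin{equation}\label{E:ORBIT}
q^2=\En y-W(y)-L,\qquad \dot y=\frac{2q}{\Gamma\beta},\qquad \dot q=\frac{\En-W'(y)}{\Gamma\beta}.
\end{equation}
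By~\eqref{E:ODE} and the identity $2s\,\pa_s\bar m+3\bar m=4\pi\rho$,
\begin{equation}\label{E:W2}
2W''=\bar m+4\pi\rho+O(\ka).
\end{equation}
Differentiating the last equation of~\eqref{E:ORBIT} along the flow now proves~\eqref{E:STURM}.

For the core, $y=s$ and~\eqref{E:W2} is exact. In that case $\pa_s\rho\le0$, with strict inequality on $[0,R_0^2)$. Hence
\[
\pa_s\bar m=4\pi\int_0^1(\pa_s\rho)(x^2s)\,x^4\dd x<0 .
\]
So for the core $W''>0$ and $W'''<0$ on the compact interval $[0,2A]$. By Lemma~\ref{L:STEADY}, $W$ converges in $C^3$ as $\delta\to0$. In particular, $W''\simeq1$ for small $\delta$.

\emph{Step 2. The coordinates.} Take a point of $\Omega$ with $L>0$ that is not on a circular orbit. The function $\En y-W(y)-L$ is strictly concave, and it is negative at $y=0$ and at $y(R_1)$. It therefore has two simple zeros
\[
0<y_-<y_+<y(R_1)<\tfrac34A.
\]
Conversely, any pair $0<y_-<y_+\le2A$ determines an orbit, with
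\[
\En=W[y_-,y_+],\qquad L=\En y_\pm-W(y_\pm)>0,\qquad q^2=(y-y_-)(y_+-y)W[y_-,y,y_+].
\]
We set
\[
y_\pm=a(1\pm z),\qquad y=a(1-z\cos\eta),\qquad q=az\sin\eta\,\sqrt{W[y_-,y,y_+]} .
\]
By~\eqref{E:ORBIT},
\[
\frac{\mathrm dt}{\mathrm d\eta}=\tau(a,z,\eta):=\frac{\Gamma\beta(y)}{2\sqrt{W[y_-,y,y_+]}} .
\]
Define $T=\int_0^{2\pi}\tau\dd\eta$, $\om=2\pi/T$ and $\theta=\om\int_0^\eta\tau\dd\eta'$. Then $\D=\om\pa_\theta$, and the parity and sign statements in (b) hold.

Let $W_\pm=W[y_-,y_\pm,y_+]$. Then $\pa_{y_\pm}\En=W_\pm$ and $\pa_{y_\pm}L=y_\mp W_\pm$, so
\[
\mathrm d\En\dd L=4a^2zW_+W_-\dd a\dd z.
\]
Since $\mathrm d\nu=4\pi^2\mathrm dt\dd E\dd L$ and $\mathrm d\En=2\Gamma\dd E$, we obtain $J=8\pi^2W_+W_-/(\Gamma\om)$.

\emph{Step 3. Monotonicity.} By the Hermite--Genocchi formula,
\[
W[y_1,y_2,y_3]=\int W''(t_1y_1+t_2y_2+t_3y_3)\dd t,
\]
where the integral is over the standard simplex, of area $\frac12$. Thus second divided differences are $C^1$ and $\simeq1$. It follows that $\tau$ is $C^1$ on the closed parameter domain and that $\tau\simeq J\simeq\pa_aE\simeq1$. Also, $\tau$ converges in $C^1$ as $\delta\to0$, and (c) follows.

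For the core, $W'''<0$ shows that all three partial derivatives of $W[\cdot,\cdot,\cdot]$ are negative. Since $y=y_-\cos^2\frac\eta2+y_+\sin^2\frac\eta2$, we get $\pa_{y_\pm}\tau>0$. Hence $\pa_{s_\pm}T>0$, and
\[
\pa_aT=(1-z)\,\pa_{s_-}T+(1+z)\,\pa_{s_+}T\simeq1.
\]
By $C^1$ convergence, $\pa_aT\simeq1$ for small $\delta$ as well. This completes (a). The remaining claim in (d) follows from $2W''(R_0^2)=M_0/R_0^3$.

\emph{Step 4. The bounds~\eqref{E:DER}.} We have $r^2\simeq y\le2a$ and $|v|^2\le\En\lesssim a$. Since $\pa_\eta\theta\simeq1$, we have $|\pa_a\eta|\lesssim1$ at fixed $(z,\theta)$. The formula for $q$ and~\eqref{E:ORBIT} then give $|\pa_aq|+|\D q|\lesssim1$. Finally,
\[
az|\sin\eta|=\sqrt{(y-y_-)(y_+-y)}\le\sqrt{2ay},
\]
and so
\[
|\pa_ay|\le\frac ya+az|\sin\eta|\,|\pa_a\eta|\lesssim\sqrt{\frac ya}.
\]
As $\mathrm dr/\mathrm dy\simeq y^{-1/2}$, this gives $|\pa_ar|\lesssim a^{-1/2}$.
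\end{proof}

\section{Linearisation and spectral properties}\label{A:SPECTRAL}

We mark first variations by a tilde and take them at fixed $(r,p,L)$. We have $\tilde\lambda=\ka e^{2\lambda}\tilde m/r$ and $\tilde\gamma=-\ka w^2\tilde\lambda/\gamma$. Since $\mathrm dv=\pi r^{-2}e^{-\lambda}\mathrm dp\dd L$,
\[
\tilde\rho=\rho_f-(\rho+\ka\Pi)\tilde\lambda,\qquad \tilde\Pi=\Pi_f-(3\Pi-\ka\Xi)\tilde\lambda,\qquad \Xi=\int\frac{w^4}{\gamma^3}\Phi(E)\dd v .
\]
The steady field equations give $(\log Ne^\lambda)'=4\pi\ka re^{2\lambda}(\rho+\ka\Pi)$. The linearised mass equation therefore reads
\[
(Ne^\lambda\tilde m)'=4\pi r^2Ne^\lambda\rho_f,
\]
that is, $Ne^\lambda\tilde m=M_f$. Varying the equation for $U'/N$ gives~\eqref{E:UF} for $u_f=\tilde U/N$, with
\begin{equation}\label{E:B}
b=\frac{e^\lambda}N\Big(1+\frac{2\ka rU'}N-4\pi\ka^2r^2e^{2\lambda}(3\Pi-\ka\Xi)\Big).
\end{equation}
The condition $u_f(\infty)=0$ fixes the time coordinate. Next, $\tilde H=\gamma\tilde U-Nw^2\tilde\lambda/\gamma=h_f$. Thus~\eqref{E:VLASOV} linearises to $\pa_tf+\D(f+\chi^2h_f)=0$, which is~\eqref{E:LIN}.

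\begin{proof}[Proof of Lemma~\ref{L:SPECTRAL}]
(a) Since $|v|\lesssim1$ on $\Omega$, the bounds on $\rho_f,\Pi_f,M_f$ follow from the Cauchy--Schwarz inequality. In particular,
\[
|F_f|\lesssim\min\{r^{-1/2},r^{-2}\}\|f\|.
\]
For $\|f\|\le1$, the functions $u_f$ and $M_f/r$ are thus uniformly bounded, equicontinuous, and $O(1/r)$ at infinity. If $f_j\rightharpoonup0$, they tend to zero pointwise, hence uniformly. Also $\|F_{f_j}\|_2\to0$ by dominated convergence.

(b) Compactness follows from (a), because $\|h_f\|_\infty\lesssim|f|_*$. Boundedness of $\D\K$ follows from Lemma~\ref{L:FIELD}. An integration by parts in $r$ gives
\begin{equation}\label{E:FORM}
\int h_{f_1}f_2\dd\nu=-\int_0^\infty b\,\frac{M_{f_1}M_{f_2}}{r^2}\dd r-4\pi\ka\int_0^\infty re^{2\lambda}\big(\Pi_{f_1}M_{f_2}+M_{f_1}\Pi_{f_2}\big)\dd r .
\end{equation}
The right-hand side is symmetric, so $\K$ is self-adjoint.

(c) Let $f=\chi\D k$. Let $\varphi(r)$ be real, with $\varphi'\in C_c^\infty(0,\infty)$ and $\varphi(\infty)=0$. Then
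\[
-\int_0^\infty\varphi'M_f\dd r=(\D k,\chi\Gamma\varphi)=-(k,\chi\Gamma\dot r\varphi').
\]
Since $e^\lambda\Gamma\dot r=N^2w$, the claim follows.

(d) The argument for $\ka=0$ is a form of Antonov's classical bound~\cite{An,KS,GR}; see~\cite{HR} for its relativistic version. We include it because we need the explicit constant.

By~\eqref{E:MON}, $\D$ has a bounded inverse on $\Hs$. The operator $\K$ annihilates functions that are odd in $\theta$, so it suffices to consider even $g\in\Hs$. Then $k=\D^{-1}g$ is odd and $\|k\|\lesssim\|g\|$.

An integration by parts in $w$ gives $\int\chi^2w^2\dd v=\rho+O(\ka)$. By~\eqref{E:FORM}, part (c) and the Cauchy--Schwarz inequality,
\[
-(\K g,g)\le\frac1{4\pi}\|F_{\chi g}\|_2^2+C\ka\|g\|^2\le\int4\pi\rho|k|^2\dd\nu+C\ka\|g\|^2 .
\]
On almost every orbit $k\in H^1_0(0,\pi)$, and $q>0$ on $(0,\pi)$. For $k\in C_c^\infty(0,\pi)$ we have
\[
\int_0^\pi\Big(|\D k|^2+\frac{\D^2q}q|k|^2\Big)\dd\theta=\int_0^\pi q^2\,|\D(k/q)|^2\dd\theta\ge0 .
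\]
The inequality extends to $H_0^1$ by density. With~\eqref{E:STURM} it gives
\[
\int(\bar m+4\pi\rho)|k|^2\dd\nu\le(1+C\ka)\|g\|^2 .
\]
Since $\rho$ is non-increasing, $4\pi\rho\le3\bar m$, which is equivalent to $4\pi\rho\le\frac34(\bar m+4\pi\rho)$. Hence $-(\K g,g)\le(\frac34+C\ka)\|g\|^2$, which is the bound on $S$.

The inverse $S^{-1}\D^{-1}$ of $\Lop|_\Hs$ is bounded and skew-symmetric for $(S\,\cdot,\cdot)$. Therefore $\Lop|_\Hs$ is skew-adjoint.

(e) By (a), only $r\rho_f$ and $r\Pi_f$ need attention, and they are treated in the same way. The Fourier modes of $g_j$ with $|n|>n_0$ have total norm $\lesssim\|\D g_j\|/n_0$. It therefore suffices to show that $\hat g_n\mapsto r\rho_f$, with $f=\chi\hat g_ne^{in\theta}$, is compact for each $n$.

By the Cauchy--Schwarz inequality, the part of the velocity integral where $r<\eps$ or $|w|<\eps$ defines an operator of norm $\lesssim\eps^{1/2}$. On the complement, for each sign of $w$,
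\[
\mathrm dv=\frac{\pi\gamma}{Nr^2|w|}\dd E\dd L .
\]
So the remaining operator has a bounded kernel with bounded support in $(r,E,L)$. Since $\mathrm d\nu\simeq\mathrm dE\dd L\dd\theta$, it is Hilbert--Schmidt. Letting $\eps\to0$ proves compactness.
\end{proof}

\end{document}
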